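\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title[The optimal linear bound in two dimensions]{The optimal linear bound on the number of negative eigenvalues of two-dimensional Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frank and Laptev bounded the number of negative eigenvalues of a Dirichlet Schr\"odinger operator on a planar open set of finite measure by a universal constant times an Orlicz norm of the potential. We replace this norm by an explicit functional of the level sets of the Green function and prove that, up to a universal constant, no smaller bound is linear in the coupling constant. On domains and on the whole plane, we characterize the attractive potentials for which the number of eigenvalues grows linearly, and those for which Weyl's law holds. We also prove a two-sided bound at fixed coupling.
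\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega\subset\R^2$ be open and let $0\leq V\in L^1_\loc(\Omega)$. We study the number $N_\Omega(V)$ of negative eigenvalues of $-\Delta-V$ with Dirichlet boundary conditions. It is defined as the maximal dimension, possibly infinite, of a subspace of $C_c^\infty(\Omega)$ on which $\int(|\nabla u|^2-V|u|^2)\,dx$ is negative definite.

Suppose that $\Omega$ has a Green function $G$, normalized by $-\Delta G(x,\cdot)=\delta_x$. This means that $\R^2\setminus\Omega$ is not polar, and it holds in particular if $|\Omega|<\infty$. To $x\in\Omega$ we assign the level
$$
t_V(x):=\inf\Big\{t\geq0:\ \int_\Omega (G(x,y)-t)_+V(y)\,dy\leq1\Big\},
$$
and we put, with the convention $1/\infty=0$,
$$
\cN_\Omega(V):=\int_{\{t_V>0\}}\frac{V(x)\,dx}{\int_{\{y:\,G(x,y)>t_V(x)\}}V(y)\,dy}\,,
\qquad
\Lambda_\Omega(V):=\sup_{\alpha>0}\frac{\cN_\Omega(\alpha V)}{\alpha}\,.
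$$
Our main result is the following.

\begin{theorem}\label{main}
There is a constant $C$ such that for every open $\Omega\subset\R^2$ with a Green function and every $0\leq V\in L^1_\loc(\Omega)$,
\begin{equation}\label{eq:main}
\frac1{49}\,\Lambda_\Omega(V)\leq\sup_{\alpha>0}\frac{N_\Omega(\alpha V)}{\alpha}\leq C\,\Lambda_\Omega(V)\,.
\end{equation}
In particular, $N_\Omega(V)\leq C\Lambda_\Omega(V)$.
\end{theorem}

This should be compared with the theorem of Frank and Laptev \cite{FrLa}, which builds on work of Solomyak \cite{So}. It states that, if $|\Omega|<\infty$, then
\begin{equation}\label{eq:fl}
N_\Omega(V)\leq C\|V\|_{\mathcal B,\Omega}
\end{equation}
with a universal $C$, where $\|V\|_{\mathcal B,\Omega}$ is the supremum of $\int_\Omega |f|V\,dx$ over all $f$ with $\int_\Omega(e^{|f|}-1-|f|)\,dx\leq|\Omega|$. By the left inequality in \eqref{eq:main}, \emph{every} bound $N_\Omega(V)\leq\Xi(V)$ with $\Xi$ homogeneous of degree one satisfies $\Lambda_\Omega\leq49\,\Xi$. Thus Theorem \ref{main} is at least as strong as \eqref{eq:fl}, and only its constant can be improved within this class of bounds. It is strictly stronger. For instance, a potential equal to $|x|^{-2}|\ln|x||^{-2}(\ln|\ln|x||)^{-1}$ near the center of a disc and zero elsewhere has infinite Orlicz norm, but $N_\Omega(\alpha V)=O(\alpha)$ by \cite{BiLa}, so that $\Lambda_\Omega(V)<\infty$.

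The functional $\cN_\Omega$ also decides whether Weyl's law holds.

\begin{theorem}\label{weyl}
Let $\Omega$ and $V$ be as in Theorem \ref{main}. As $\alpha\to\infty$, the three conditions $N_\Omega(\alpha V)=O(\alpha)$, $\cN_\Omega(\alpha V)=O(\alpha)$ and $\Lambda_\Omega(V)<\infty$ are equivalent. If $V\in L^1(\Omega)$, then
\begin{equation}\label{eq:weyl}
\lim_{\alpha\to\infty}\alpha^{-1}N_\Omega(\alpha V)=\frac1{4\pi}\int_\Omega V\,dx
\end{equation}
holds if and only if
\begin{equation}\label{eq:weylgeom}
\lim_{\alpha\to\infty}\alpha^{-1}\cN_\Omega(\alpha V)=\frac1{4\pi}\int_\Omega V\,dx\,.
\end{equation}
\end{theorem}

The plane has no Green function, but it is the union of $\Omega_1=\{|x|<2\}$ and $\Omega_2=\{|x|>1\}$. In complex notation their Green functions are
$$
G(x,y)=\frac1{2\pi}\ln\frac{|R^2-x\bar y|}{R\,|x-y|}
$$
with $R=2$ and $R=1$, respectively. So the following criterion involves only integrals of $V$ over discs, exteriors of discs and half-planes.

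\begin{corollary}\label{plane}
There is a constant $C$ such that for all $0\leq V\in L^1_\loc(\R^2)$,
\begin{equation}\label{eq:plane}
N_{\R^2}(V)\leq1+C\big(\Lambda_{\Omega_1}(V)+\Lambda_{\Omega_2}(V)\big).
\end{equation}
One has $N_{\R^2}(\alpha V)=O(\alpha)$ as $\alpha\to\infty$ if and only if the right side is finite. For $V\in L^1(\R^2)$, Weyl's law \eqref{eq:weyl} holds on $\R^2$ if and only if \eqref{eq:weylgeom} holds on $\Omega_1$ and on $\Omega_2$.
\end{corollary}

Theorem \ref{main} compares two suprema over $\alpha$. There is also a two-sided bound at each fixed coupling, in less explicit terms. By an \emph{annulus} we mean a set $\{r<|x-a|<R\}$ with $0\leq r<R\leq\infty$. For compact $E$ in an open set $O$, let $\capa(E,O)$ be the infimum of $\int|\nabla u|^2dx$ over $u\in C_c^\infty(O)$ with $u\geq1$ on $E$. Let $\cP_\Omega(V)$ be the maximal number of disjoint annuli $A_j$ for which there are compact sets $E_j\subset A_j\cap\Omega$ with $\int_{E_j}V\,dx>\capa(E_j,A_j\cap\Omega)$.

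\begin{theorem}\label{packing}
There is a constant $C$ such that for every open $\Omega\subset\R^2$ and every $0\leq V\in L^1_\loc(\Omega)$,
$$
\cP_\Omega(V)\leq N_\Omega(V)\leq C\,\cP_\Omega(CV)\,.
$$
\end{theorem}

This implies \eqref{eq:fl} directly. Indeed, if $A\cap\Omega$ carries a bound state, then $\|V\|_{\mathcal B,A\cap\Omega}$ is bounded below by Trudinger's inequality, and the norm is superadditive in the set; see \cite[Proposition 2.1 and Lemma A.1]{FrLa}.

For a potential of variable sign, our upper bounds apply to its attractive part. The lower bounds and the necessity statements concern attractive potentials only. We do not determine the sharp constants.

The proofs of \eqref{eq:fl} and its predecessors cover $\Omega$ by cubes. Our proof of Theorem \ref{main} uses no covering. Instead we compare $t_{\alpha V}(x)$ with the value on the diagonal of the difference between the Green functions of $-\Delta$ and $-\Delta+\alpha V$. The logarithmic derivatives of these two quantities in $\alpha$ are, respectively, the density of $\alpha^{-1}\cN_\Omega(\alpha V)$ and the density of a smoothed version of $\alpha^{-1}N_\Omega(\alpha V)$. The difficulty is that the two quantities are not close pointwise. We write the integral of their difference as the trace of a product of three operators and estimate it with the help of a maximal inequality.

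\medskip

We now describe the background. In dimension $d\geq3$, by the Cwikel--Lieb--Rozenblum inequality, the number of eigenvalues has semiclassical growth exactly when $V\in L^{d/2}$, and then Weyl's law holds. Birman and Laptev \cite{BiLa} found that for $d=2$ an integrable potential may produce superlinear growth, or linear growth with a coefficient different from Weyl's. Laptev and Solomyak characterized linear growth and Weyl's law for radial potentials \cite{LaSo1}, and under an integrability assumption on the non-radial part \cite{LaSo2}. Sufficient conditions for general potentials were given in \cite{So,GrNa,Sh,KaSh}. The characterization for general potentials is stated as an open problem in \cite{LaSo2} and \cite{FrLa}. Karuhanga and Shargorodsky \cite[Section 1]{KaSh} ask for a bound $N_{\R^2}(V)\leq1+\Xi(V)$, with $\Xi$ of linear growth, such that $\Xi(V)$ is finite whenever $N_{\R^2}(\alpha V)=O(\alpha)$. Corollary \ref{plane} answers these questions for attractive potentials.

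Several of our tools have a history. Averaging a potential over windows adapted to its size goes back to Otelbaev and to Fefferman and Phong; see \cite{Fe} and the recent paper \cite{NuRo}, which treats the subcritical case. The set $\{G(x,\cdot)>t_V(x)\}$ has mean exit time one for the Brownian motion time-changed by $V$, and the relation between exit times, volumes and heat kernels is familiar under volume doubling \cite{GrTe}. Splitting a kernel at an $x$-dependent level is in the spirit of Cwikel \cite{Cw}, and our maximal inequality is proved by the filling scheme of ergodic theory \cite{ChOr}. The lower bound in Theorem \ref{packing} is the standard test function argument, used with disjoint annuli by Grigor'yan, Netrusov and Yau \cite{GrNeYa}. The upper bound follows Rozenblum's covering strategy \cite{Ro}. Its closest relatives are the bounds with cubes for $d\geq3$ in \cite{Fe,KeSa} and the higher order Cheeger inequality for planar graphs in \cite{LeOvTr}.

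\medskip

Section \ref{sec:strategy} states the ingredients and deduces Theorems \ref{main} and \ref{weyl} and Corollary \ref{plane} from them. The ingredients are proved in Sections \ref{sec:maximal} and \ref{sec:levels} and in Appendix \ref{sec:local}. Theorem \ref{packing} is proved in Section \ref{sec:covering}. Appendix \ref{sec:potential} contains the potential theory that we use.


\section{Strategy of the proof}\label{sec:strategy}

We work with real functions and write $d\mu=V\,dx$, $G_x=G(x,\cdot)$ and $N(\alpha)=N_\Omega(\alpha V)$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\mu)$. Pointwise statements refer to Lebesgue points $x$ of $V$ with $V(x)>0$; these have full $\mu$-measure.

We use the classical fact that \eqref{eq:weyl} holds, on any open set, for bounded $V$ with compact support. (See \cite{BiLa} for $\R^2$ and \cite[Corollary 1.2]{FrLa} for bounded sets; the general case follows by domain monotonicity.) By monotonicity in $V$, one therefore always has
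\begin{equation}\label{eq:liminf}
\liminf_{\alpha\to\infty}\alpha^{-1}N(\alpha)\geq\frac{\mu(\Omega)}{4\pi}\,.
\end{equation}

We begin with the geometric quantities. Let
$$
m_x(t):=\mu(\{G_x>t\})\,,\qquad
\zeta_x(t):=\int(G_x-t)_+\,d\mu=\int_t^\infty m_x(s)\,ds\,,
$$
and, with $t_\alpha:=t_{\alpha V}$,
$$
w_\alpha(x):=\frac{\1_{\{t_\alpha(x)>0\}}}{\alpha\,m_x(t_\alpha(x))}\,,\qquad
W_\alpha(x):=\alpha\,\|(G_x-t_\alpha(x))_+\|^2\,.
$$
Then $\alpha^{-1}\cN_\Omega(\alpha V)=\int w_\alpha\,d\mu$, and $\alpha w_\alpha(x)$ is non-decreasing in $\alpha$. The function $G_x$ is bounded away from $x$, and $G_x(y)+(2\pi)^{-1}\ln|x-y|$ is continuous at $y=x$. Hence $m_x(t)\sim c_xe^{-4\pi t}$ as $t\to\infty$, with $c_x>0$. Since $w_\alpha=\zeta_x(t_\alpha)/m_x(t_\alpha)$ for large $\alpha$, we obtain
\begin{equation}\label{eq:wlimit}
\lim_{\alpha\to\infty}w_\alpha(x)=\frac1{4\pi}\,.
\end{equation}

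If $\mu$ is finite, then $G_x\in L^2(\mu)$, and $m_x$ is positive and continuous on $(0,\infty)$. Differentiating $\zeta_x(t_\alpha)=1/\alpha$ gives $\alpha\,\partial_\alpha t_\alpha=w_\alpha$ where $t_\alpha>0$. Moreover, $W_\alpha=2\alpha\int_{t_\alpha}^\infty\zeta_x(t)\,dt$. Therefore
\begin{equation}\label{eq:W}
t_\alpha=\int_0^\alpha w_\beta\,\frac{d\beta}\beta\,,\qquad
W_\alpha=2\alpha\int_\alpha^\infty w_\beta\,\frac{d\beta}{\beta^2}\,,
\end{equation}
and consequently
\begin{equation}\label{eq:Wprop}
w_\alpha\leq W_\alpha\,,\qquad W_{2\alpha}\leq2W_\alpha\,,\qquad t_{2\alpha}-t_\alpha\leq W_\alpha\,.
\end{equation}

Next we introduce the spectral quantities. Let $H$ be the completion of $C_c^\infty(\Omega)$ in the norm $\|u\|_H=\|\nabla u\|_{L^2(\Omega)}$, and let $J$ be the closure of the embedding of $C_c^\infty(\Omega)\subset H$ into $L^2(\mu)$. Let $K$ be the integral operator on $L^2(\mu)$ with kernel $G$. We recall the Birman--Schwinger principle: $N(\alpha)$ is the dimension of the spectral subspace of $J^*J$ for $(1/\alpha,\infty)$; the operator $J$ is bounded if and only if $K$ is; and in that case $K=JJ^*$. In particular, if $N(\alpha)$ is finite for some $\alpha$, then it vanishes for small $\alpha$.

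Our first ingredient is qualitative.

\begin{proposition}\label{apriori}
If $\mu$ is finite and $\int W_1\,d\mu<\infty$, then $K$ is Hilbert--Schmidt.
\end{proposition}

In the next three statements we assume that \emph{$\mu$ is finite and $K$ is Hilbert--Schmidt}. We denote the eigenvalues of $K$ by $\kappa_1\geq\kappa_2\geq\ldots$ The operator $R_\alpha:=K(1+\alpha K)^{-1}$ has the symmetric kernel $R_\alpha(x,\cdot)=(1+\alpha K)^{-1}G_x$. We put
$$
\rho_\alpha(x):=\alpha\,\|R_\alpha(x,\cdot)\|^2\,,\qquad Z(\alpha):=\int\rho_\alpha\,d\mu\,,\qquad L_\alpha:=\sup_{0<\beta\leq\alpha}\frac{N(\beta)}\beta\,.
$$
Note that $L_\alpha<\infty$. We have
\begin{equation}\label{eq:Z}
Z(\alpha)=\sum_j\frac{\alpha\kappa_j^2}{(1+\alpha\kappa_j)^2}=\int_0^\infty\frac{N(\alpha s)}{\alpha s}\,\frac{2s\,ds}{(1+s)^3}\geq\frac{N(\alpha)}{4\alpha}\,,
\end{equation}
and $2s(1+s)^{-3}ds$ is a probability measure. The two main ingredients compare $W_\alpha$ with $\rho_\alpha$.

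\begin{proposition}\label{lower}
The operator $U_\alpha$ on $L^2(\mu)$ with kernel $\alpha(G(x,y)-t_\alpha(x))_+$ satisfies $U_\alpha1\leq1$, $\|U_\alpha\|\leq6$ and
$$
\sqrt{W_\alpha}\leq\sqrt{\rho_\alpha}+U_\alpha\sqrt{\rho_\alpha}\qquad\mu\text{-a.e.}
$$
\end{proposition}

\begin{proposition}\label{upper}
There is a universal constant $C$ such that for all $\alpha>0$ and all measurable $S\subset\Omega$,
$$
\int_S\rho_\alpha\,d\mu\leq C\int_SW_\alpha\,d\mu+C\,L_\alpha^{2/3}\Big(\int_SW_\alpha\,d\mu\Big)^{1/3}.
$$
\end{proposition}

For Theorem \ref{weyl} we also need a pointwise form of \eqref{eq:liminf}.

\begin{lemma}\label{local}
For $\mu$-a.e.\ $x$ one has $\liminf_{\alpha\to\infty}\rho_\alpha(x)\geq1/(4\pi)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\Lambda=\Lambda_\Omega(V)$ and $L=\sup_\alpha N(\alpha)/\alpha$.

Suppose that $L<\infty$. Then $\mu$ is finite by \eqref{eq:liminf}, and $\kappa_j\leq L/j$, so $K$ is Hilbert--Schmidt. By \eqref{eq:Wprop}, Proposition \ref{lower} and \eqref{eq:Z},
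$$
\int w_\alpha\,d\mu\leq\int W_\alpha\,d\mu\leq49\,Z(\alpha)\leq49\,L\,.
$$
This is the left inequality in \eqref{eq:main}.

Suppose that $\Lambda<\infty$. Then $\mu$ is finite by \eqref{eq:wlimit} and Fatou's lemma, and $\int W_\alpha\,d\mu\leq2\Lambda$ for all $\alpha$ by \eqref{eq:W}. By Proposition \ref{apriori}, $K$ is Hilbert--Schmidt. Now \eqref{eq:Z} and Proposition \ref{upper} with $S=\Omega$ give
$$
L_\alpha\leq4\sup_{\beta\leq\alpha}Z(\beta)\leq C\Lambda+C\,L_\alpha^{2/3}\Lambda^{1/3}\,.
$$
Since $L_\alpha$ is finite, we conclude that $L_\alpha\leq C'\Lambda$ with a universal $C'$. It remains to let $\alpha\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
If $N(\alpha)=O(\alpha)$, then $N$ vanishes near $0$, so $L<\infty$. By Theorem \ref{main}, $N(\alpha)=O(\alpha)$ is therefore equivalent to $\Lambda<\infty$, and the latter implies $\cN_\Omega(\alpha V)=O(\alpha)$. Conversely, assume that $\cN_\Omega(\alpha V)=O(\alpha)$. Then $\mu$ is finite by \eqref{eq:wlimit}, and $\sup_{\alpha\geq1}\int w_\alpha\,d\mu<\infty$ because $\alpha w_\alpha$ is monotone. By \eqref{eq:W} and Proposition \ref{apriori}, $K$ is Hilbert--Schmidt. Hence $\int w_\alpha\,d\mu\leq\int W_\alpha\,d\mu\leq\alpha\|K\|_\HS^2$, which controls $\alpha\leq1$. Thus $\Lambda<\infty$.

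Now let $\mu$ be finite and put $c=1/(4\pi)$. By what we have shown, each of \eqref{eq:weyl} and \eqref{eq:weylgeom} implies $L<\infty$, so that $K$ is Hilbert--Schmidt.

Assume \eqref{eq:weyl}. Then $Z(\alpha)\to c\mu(\Omega)$ by \eqref{eq:Z}. By Lemma \ref{local} and dominated convergence, $\int(c-\rho_\alpha)_+\,d\mu\to0$. Together these give $e_\alpha:=|\rho_\alpha-c|^{1/2}\to0$ in $L^2(\mu)$. Proposition \ref{lower} yields
$$
w_\alpha\leq(2\sqrt c+e_\alpha+U_\alpha e_\alpha)^2\leq8c+2(e_\alpha+U_\alpha e_\alpha)^2\,,
$$
and the last term tends to zero in $L^1(\mu)$. So \eqref{eq:wlimit} can be integrated, and \eqref{eq:weylgeom} follows.

Assume \eqref{eq:weylgeom}. By \eqref{eq:wlimit} and Scheff\'e's lemma, $w_\alpha\to c$ in $L^1(\mu)$. By \eqref{eq:W}, $\int_SW_\alpha\,d\mu\to2c\mu(S)$ for every $S$. Let $F\subset\Omega$ be a compact set on which $V$ is bounded, put $S=\Omega\setminus F$, and denote by a superscript $F$ the quantities for the potential $V\1_F$. By Lemma \ref{resolvent}, $0\leq R_\alpha(x,y)\leq R^F_\alpha(x,y)$ on $F\times F$. Since the kernel is symmetric,
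$$
Z(\alpha)\leq Z^F(\alpha)+2\int_S\rho_\alpha\,d\mu\,.
$$
Weyl's law for $V\1_F$ gives $Z^F(\alpha)\to c\mu(F)$. Hence, by Proposition \ref{upper},
$$
\limsup_{\alpha\to\infty}Z(\alpha)\leq c\mu(\Omega)+C\mu(S)+C\,L^{2/3}\mu(S)^{1/3}\,.
$$
Since $\mu(S)$ can be made arbitrarily small, $\limsup Z(\alpha)\leq a:=c\mu(\Omega)$.

Suppose that $N(\alpha_k)\geq(a+2\epsilon)\alpha_k$ for some $\epsilon>0$ and $\alpha_k\to\infty$. By monotonicity, $N(\alpha_ks)\geq(a+\epsilon)\alpha_ks$ for $s$ in an interval $[1,1+\delta]$ independent of $k$. Then \eqref{eq:liminf}, \eqref{eq:Z} and Fatou's lemma give $\liminf Z(\alpha_k)>a$, a contradiction. Together with \eqref{eq:liminf}, this proves \eqref{eq:weyl}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{plane}]
Let $1<R\leq2$. Choose smooth functions $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$, supported in $\{|x|<R\}$ and in $\Omega_2$, respectively. For $u\in C_c^\infty(\R^2)$,
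$$
\sum_{i=1}^2\int|\nabla(\chi_iu)|^2\,dx\leq\int|\nabla u|^2\,dx+C_R\int_{1<|x|<R}u^2\,dx\,.
$$
If $u$ is orthogonal to the first $k\geq1$ Neumann eigenfunctions of $\{1<|x|<R\}$, the right side is at most $(1+\epsilon_{k,R})\int|\nabla u|^2dx$, where $\epsilon_{k,R}\to0$ as $k\to\infty$. By the variational principle,
\begin{equation}\label{eq:ims}
N_{\R^2}(V)\leq k+N_{\{|x|<R\}}((1+\epsilon_{k,R})V)+N_{\Omega_2}((1+\epsilon_{k,R})V)\,.
\end{equation}
With $k=1$ and $R=2$, Theorem \ref{main} gives \eqref{eq:plane}. The criterion for linear growth follows from \eqref{eq:plane}, from $N_{\Omega_i}\leq N_{\R^2}$ and from Theorem \ref{weyl}.

Weyl's law passes from an open set $O$ to any open $O'\subset O$ with $|\partial O'|=0$. This follows from $N_{O'}+N_{O\setminus\overline{O'}}\leq N_O$ and \eqref{eq:liminf}. Hence \eqref{eq:weyl} on $\R^2$ implies \eqref{eq:weyl} on $\Omega_1$ and $\Omega_2$. Conversely, if it holds on these two sets, then it holds on $\{|x|<R\}$. We apply \eqref{eq:ims} to $\alpha V$ and let $\alpha\to\infty$, then $k\to\infty$ and finally $R\to1$. This gives the upper bound matching \eqref{eq:liminf} on $\R^2$. The claim now follows from Theorem \ref{weyl}.
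\end{proof}


\section{The maximal inequality}\label{sec:maximal}

In this section we prove Proposition \ref{lower}.

\begin{proof}[Proof of Proposition \ref{lower}]
Write $U=U_\alpha$ and $P=\alpha R_\alpha$. The definition of $t_\alpha$ gives $U1\leq1$, and $U$ is bounded because its kernel is at most $\alpha G$. By Lemma \ref{resolvent}, $P$ has a non-negative symmetric kernel, $P1\leq1$, and
\begin{equation}\label{eq:UP}
U(x,y)\leq P(x,y)+\int U(x,z)P(z,y)\,d\mu(z)\,.
\end{equation}
Taking the $L^2(\mu)$ norm in $y$, using Minkowski's inequality and dividing by $\sqrt\alpha$, we obtain the asserted bound on $\sqrt{W_\alpha}$.

To estimate $\|U\|$, let $0\leq f\in L^2(\mu)$ and $\lambda>0$. Since $\|P\|=\alpha\kappa_1/(1+\alpha\kappa_1)<1$, the contraction principle provides $\phi\in L^2(\mu)$ with
$$
\phi=(f-\lambda+P\phi)_+\,.
$$
Let $E=\{\phi>0\}$. We have $f-\lambda\leq\phi-P\phi$, and \eqref{eq:UP} gives $U(\phi-P\phi)\leq P\phi$. Thus $Uf\leq\lambda+P\phi$. Outside $E$ we have $P\phi\leq\lambda-f\leq\lambda$. Hence $\{Uf>2\lambda\}\subset E$.

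On $E$ we have $f-\lambda=\phi-P\phi$. Since $P$ is symmetric and $P1\leq1$,
$$
\int_E(f-\lambda)\,d\mu=\int\phi\,d\mu-\int_EP\phi\,d\mu\geq0\,.
$$
So $\lambda\mu(E)\leq\int_Ef\,d\mu\leq\int_{\{f>\lambda/2\}}f\,d\mu+\lambda\mu(E)/2$. It follows that
$$
\|Uf\|^2=8\int_0^\infty\lambda\,\mu(\{Uf>2\lambda\})\,d\lambda\leq16\int_0^\infty\!\!\int_{\{f>\lambda/2\}}f\,d\mu\,d\lambda=32\,\|f\|^2\,.
$$
As the kernel of $U$ is non-negative, $\|U\|\leq\sqrt{32}<6$.
\end{proof}


\section{The comparison of levels}\label{sec:levels}

Here we prove Propositions \ref{upper} and \ref{apriori}. We use the truncated Green functions $g_{x,t}:=\min\{G_x,t\}$, whose properties are collected in Lemma \ref{truncation}.

Assume for now that $\mu$ is finite and $K$ is Hilbert--Schmidt. The spectral counterpart of $t_\alpha$ is
$$
\theta_\alpha(x):=\alpha\,\langle G_x,(1+\alpha K)^{-1}G_x\rangle=\alpha\int G(x,y)R_\alpha(x,y)\,d\mu(y)\,.
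$$
Since $\rho_\alpha(x)=\alpha\langle G_x,(1+\alpha K)^{-2}G_x\rangle$, the spectral theorem gives
\begin{equation}\label{eq:theta}
\rho_{2\alpha}\leq2\rho_\alpha\,,\qquad\theta_{2\alpha}-\theta_\alpha\geq\tfrac12\rho_\alpha\,.
\end{equation}
The kernel of $K-R_\alpha=\alpha K(1+\alpha K)^{-1}K$ is $\alpha\langle G_x,(1+\alpha K)^{-1}G_y\rangle$. By the Schwarz inequality,
\begin{equation}\label{eq:offdiag}
G(x,y)-R_\alpha(x,y)\leq\max\{\theta_\alpha(x),\theta_\alpha(y)\}\,.
\end{equation}

One side of the comparison is pointwise. As $R_\alpha(x,y)\geq0$ and $\alpha R_\alpha1\leq1$,
\begin{equation}\label{eq:easy}
\theta_\alpha(x)-t_\alpha(x)\leq\alpha\int(G_x-t_\alpha(x))_+R_\alpha(x,\cdot)\,d\mu\leq\sqrt{W_\alpha(x)\rho_\alpha(x)}\,.
\end{equation}
The other side is the key step of the paper.

\begin{lemma}\label{key}
There is a universal constant $C$ such that for all $\alpha>0$ and all measurable $S\subset\Omega$, with $Y:=\int_SW_\alpha\,d\mu$,
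$$
\int_S(t_\alpha-\theta_\alpha)_+\,d\mu\leq CY+C\,L_\alpha^{2/3}Y^{1/3}\,.
$$
\end{lemma}

\begin{proof}
Replacing $V$ by $\alpha V$ multiplies $\mu$ and $L_\alpha$ by $\alpha$. So we may assume that $\alpha=1$, and we drop the index from $t$, $\theta$, $R$ and $U$. By monotone convergence we may also assume that $\theta<t$ on $S$ and that $t$ is bounded on $S$. Put $n:=\int_S(t-\theta)\,d\mu<\infty$ and
$$
f_x:=g_{x,t(x)}-g_{x,\theta(x)}\in H\,,\qquad Bh:=\int_Sh(x)f_x\,d\mu(x)\,.
$$
By Lemma \ref{truncation}, $\|f_x\|_H^2\leq t(x)-\theta(x)$. So $B:L^2(S,\mu)\to H$ satisfies $\|B\|_\HS^2\leq n$.

\emph{Step 1. We show that $\|B\|\leq3$.} Write $B=B_\theta-B_t$, where, for $\tau\in\{\theta,t\}$ and $h$ extended by zero,
$$
B_\tau h:=J^*h-\int_Sh(x)\,g_{x,\tau(x)}\,d\mu(x)\,.
$$
Abbreviate $g_x=g_{x,\tau(x)}$. Then $\|B_\tau h\|_H^2=\iint\Gamma(x,y)h(x)h(y)\,d\mu(x)d\mu(y)$ with
$$
\Gamma(x,y)=G(x,y)-g_x(y)-g_y(x)+\langle g_x,g_y\rangle_H\,.
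$$
Lemma \ref{truncation} gives $\langle g_x,g_y\rangle_H\leq\min\{g_x(y),g_y(x)\}$. Using this, the inequality $\tau\geq\theta$ on $S$, and \eqref{eq:offdiag}, we find
\begin{align*}
\Gamma(x,y)&\leq G(x,y)-\max\{g_x(y),g_y(x)\}\\
&=\big(G(x,y)-\max\{\tau(x),\tau(y)\}\big)_+\leq R(x,y)\,.
\end{align*}
Hence $\|B_\tau h\|_H^2\leq\langle h,Rh\rangle\leq\|h\|^2$ for $h\geq0$. Splitting a general $h$ into its positive and negative parts gives $\|B_\tau\|\leq\sqrt2$. So $\|B\|\leq2\sqrt2\leq3$.

\emph{Step 2. We write $n$ as a trace.} Let $U_S=\1_SU:L^2(\mu)\to L^2(S,\mu)$, so that $\|U_S\|_\HS^2=Y$. For $x\in S$ we have $t(x)>0$, and therefore $\int U(x,y)\,d\mu(y)=1$. Moreover, $f_x(y)=t(x)-\theta(x)$ whenever $U(x,y)>0$. The Hilbert--Schmidt operator $JB$ has the kernel $(y,x)\mapsto f_x(y)$. Thus
$$
n=\int_S\int f_x(y)\,U(x,y)\,d\mu(y)\,d\mu(x)=\Tr(JT)\,,\qquad T:=BU_S\,.
$$
By Step 1 and Proposition \ref{lower}, the singular values of $T$ satisfy
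$$
s_j(T)\leq18\,,\qquad\sum_js_j(T)\leq\|B\|_\HS\|U_S\|_\HS\leq\sqrt{nY}\,.
$$

\emph{Step 3. Conclusion.} If $\kappa_j>1$, then $j\leq N(\beta)\leq L_1\beta$ for $1/\kappa_j<\beta\leq1$. Hence $s_j(J)=\sqrt{\kappa_j}\leq1+\sqrt{L_1/j}$ for all $j$. If $0\leq s_j\leq b$ and $\sum s_j\leq a$, then $\sum j^{-1/2}s_j\leq b\int_0^{a/b}x^{-1/2}dx=2\sqrt{ab}$. By von Neumann's trace inequality,
$$
n\leq\sum_js_j(J)\,s_j(T)\leq\sqrt{nY}+2\sqrt{18L_1}\,(nY)^{1/4}\,.
$$
One of the two terms on the right is at least $n/2$. So $n\leq4Y$ or $n\leq CL_1^{2/3}Y^{1/3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
By \eqref{eq:theta}, \eqref{eq:easy} and \eqref{eq:Wprop},
\begin{align*}
\tfrac12\rho_\alpha&\leq(\theta_{2\alpha}-t_{2\alpha})+(t_{2\alpha}-t_\alpha)+(t_\alpha-\theta_\alpha)\\
&\leq2\sqrt{W_\alpha\rho_\alpha}+W_\alpha+(t_\alpha-\theta_\alpha)_+\,.
\end{align*}
Since $2\sqrt{W_\alpha\rho_\alpha}\leq\rho_\alpha/4+4W_\alpha$, this gives $\rho_\alpha\leq20\,W_\alpha+4(t_\alpha-\theta_\alpha)_+$. We integrate over $S$ and apply Lemma \ref{key}.
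\end{proof}

We now drop the assumption on $K$.

\begin{proof}[Proof of Proposition \ref{apriori}]
Let $\Phi(t):=\sup_{o\in\Omega}\mu(\{G_o>t\})$. We first show that $t\Phi(t)$ is bounded.

Since $\|g_{o,t}\|_H^2\leq t$ and $H$ embeds into $L^2_\loc(\Omega)$, we have $|\{G_o>t\}\cap Q|\leq C_Q/t$ for every compact $Q\subset\Omega$. As $V\in L^1(\Omega)$, it follows that $\Phi(t)\to0$ as $t\to\infty$. The function $w_1\leq W_1$ is integrable. So there is a $t_0$ such that $\int_Ew_1\,d\mu\leq1/4$ whenever $\mu(E)\leq\Phi(t_0)$.

Let $t\geq t_0$, and suppose that $E=\{G_o>t\}$ satisfies $t\mu(E)\geq4$. Put $F=\{x\in E:\ \zeta_x(t/2)\leq1\}$. By Lemma \ref{truncation},
$$
t\mu(F)^2\leq\iint_{F\times F}G\,d\mu\,d\mu\leq\frac t2\,\mu(F)^2+\mu(F)\,,
$$
so $\mu(F)\leq2/t\leq\mu(E)/2$. For $x\in E\setminus F$ we have $t_1(x)>t/2$, and hence $w_1(x)\geq1/\Phi(t/2)$. Therefore $\mu(E)/(2\Phi(t/2))\leq1/4$. We have shown that
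$$
t\Phi(t)\leq\max\{4,\tfrac t2\Phi(\tfrac t2)\}\qquad\text{for}\ t\geq t_0\,.
$$
By iteration, $t\Phi(t)\leq b:=\max\{4,t_0\mu(\Omega)\}$ for all $t>0$.

In particular, $t_1(x)\leq b\,w_1(x)$, and
$$
\|g_{x,t_1(x)}\|^2=\int_0^{t_1(x)}2s\,m_x(s)\,ds\leq2b\,t_1(x)\leq2b^2w_1(x)\,.
$$
Thus $\|G_x\|^2\leq2W_1(x)+4b^2w_1(x)$, which is $\mu$-integrable.
\end{proof}


\section{The covering by annuli}\label{sec:covering}

This section is devoted to Theorem \ref{packing} and is independent of the previous ones. Let $W\geq0$ be bounded with compact support in $\Omega$. We call an open set $O$ \emph{binding} if $N_{O\cap\Omega}(W)\geq1$. Since points have zero capacity, a disc is binding if and only if the punctured disc is, and we do not distinguish between the two. A \emph{cell} is a set $E=\{r\leq|x-a|\leq R\}$ with $0\leq r<R\leq\infty$. Its enlargement is the annulus $E^*=\{r/2<|x-a|<2R\}$.

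\begin{lemma}\label{covering}
Let $k$ be the maximal number of disjoint binding annuli, and assume that $1\leq k<\infty$. Then $\R^2$ is covered, up to a finite set, by at most $Ck$ cells whose enlargements are not binding and overlap with multiplicity at most $C$. The constant $C$ is universal.
\end{lemma}

\begin{proof}
\emph{Step 1. Piercing the binding discs.} There are binding discs, and their radii are bounded below because $W$ is bounded. Choose a binding disc $D$ whose radius $\sigma$ is less than twice the infimum. Every binding disc that meets $D$ contains a point of the lattice $(\sigma/2)\mathbb Z^2$ lying in the concentric double of $D$. We keep these at most $81$ lattice points, discard the discs that meet $D$, and repeat. The chosen discs are disjoint, so the process ends after at most $k$ steps. We obtain a set $X$ of $n$ points, $1\leq n\leq81k$, which meets every binding disc.

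Let $d(x)=\dist(x,X)$. Take a maximal family of disjoint discs $\{|x-x_i|<d(x_i)/20\}$ with $x_i\notin X$. The \emph{Whitney cells} $\{|x-x_i|\leq d(x_i)/4\}$ cover $\R^2\setminus X$. Their enlargements have bounded multiplicity, and they avoid $X$, so they are not binding. By comparing areas we see that for $z\in X$, $\sigma>0$ and $M\geq1$ the set
\begin{equation}\label{eq:thick}
\{x:\ |x-z|\leq M\sigma,\ d(x)\geq\sigma/M\}
\end{equation}
meets at most $C_M$ Whitney cells.

\emph{Step 2. Clusters.} We call a non-empty $Y\subset X$ a cluster if $\delta_Y:=\dist(Y,X\setminus Y)\geq100\diam Y$, where $\delta_X=\infty$. Two clusters are nested or disjoint, since otherwise $\diam Y\geq\delta_{Y'}\geq100\diam Y'$ and vice versa. So there are fewer than $2n$ clusters. For each of them we fix $z_Y\in Y$ and put
$$
A_Y:=\{2\diam Y<|x-z_Y|<\delta_Y/2\}\,.
$$
These annuli are disjoint. Indeed, if $Y\cap Y'=\emptyset$, then $|z_Y-z_{Y'}|\geq\max\{\delta_Y,\delta_{Y'}\}$. If $Y\subsetneq Y'$, then $\delta_Y\leq\diam Y'$, so $A_Y$ lies in the hole of $A_{Y'}$. Note also that $d(x)\geq|x-z_Y|/2$ on $A_Y$.

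We claim that the points outside $X\cup\bigcup_YA_Y$ are covered by $Cn$ Whitney cells. Enumerate $X$ so that $z_j$ has maximal distance, say $\sigma_j$, from $\{z_1,\ldots,z_{j-1}\}$, and put $\sigma_1=\infty$. The $\sigma_j$ are non-increasing, and for each $\epsilon>0$ every point of $X$ is at distance less than $\epsilon$ from some $z_j$ with $\sigma_j\geq\epsilon$.

Let $x\notin X\cup\bigcup_YA_Y$ and $d=d(x)$. The set $Y=\{z\in X:\ |z-x|<10d\}$ has diameter at least $d/100$, since otherwise it would be a cluster with $x\in A_Y$. Taking $\epsilon=d/200$, we find $z_i,z_j$ with $i<j$ within distance $11d$ of $x$ such that $d/200\leq\sigma_j\leq|z_i-z_j|\leq22d$. So $x$ belongs to the set \eqref{eq:thick} with $z=z_j$, $\sigma=\sigma_j$ and $M=2200$. This proves the claim.

\emph{Step 3. Cutting the annuli.} Write $A_Y=\{r<|x-z_Y|<R\}$. Put $r_0=r$. As long as $r_i<R$, let $r_{i+1}\leq R$ be maximal such that $\{r_i<|x-z_Y|<r_{i+1}\}$ is not binding. The maximum is attained because test functions have compact support, and it exceeds $r_i$ because $W$ is bounded. By maximality, the annuli $\{r_i<|x-z_Y|<r_{i+2}\}$ are binding. Hence the process terminates, and the total number of radii, over all clusters, is at most $2k+4n$.

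Whenever $4r_i<r_{i+1}$, we select the cell $\{2r_i\leq|x-z_Y|\leq r_{i+1}/2\}$. The enlargements of all these cells are disjoint and not binding. The rest of $A_Y$ lies in the sets \eqref{eq:thick} with $z=z_Y$, $M=4$ and $\sigma=r_i\in(0,\infty)$, each of which is covered by boundedly many Whitney cells. Altogether we have used at most $Ck$ cells.
\end{proof}

\begin{proof}[Proof of Theorem \ref{packing}]
Each annulus counted by $\cP_\Omega(V)$ supports a test function of negative energy, and these functions have disjoint supports. This proves the lower bound.

For the upper bound we may assume, by monotone convergence, that $V$ is bounded with compact support in $\Omega$. Let $W=C_0V$, with $C_0\geq1$ to be chosen, and let $k$ be as in Lemma \ref{covering}. Maz'ya's criterion \cite[Chapter 2]{Ma} states that $N_O(W)=0$ provided $4\int_EW\,dx\leq\capa(E,O)$ for all compact $E\subset O$. Hence $k\leq\cP_\Omega(4C_0V)$. If $k=0$, then $\R^2$ is not binding and $N_\Omega(V)=0$. So we may assume that $1\leq k<\infty$ and take the cells from the lemma.

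For each cell $E$ we require $u\in C_c^\infty(\Omega)$, extended by zero, to have mean zero on $\{r/2<|x-a|<r\}$ and on $\{R<|x-a|<2R\}$. The condition is omitted if $r=0$ or $R=\infty$, respectively. Let $\chi$ be a radial cut-off function, equal to one on $E$, which passes to zero within these two collars and is obtained from fixed profiles by scaling. Since $E^*$ is not binding, the Poincar\'e inequality on the collars gives
$$
C_0\int_EVu^2\,dx\leq\int|\nabla(\chi u)|^2\,dx\leq C\int_{E^*}|\nabla u|^2\,dx\,.
$$
Summing over the cells, we obtain $C_0\int Vu^2dx\leq C_1\int|\nabla u|^2dx$ with a universal $C_1\geq1$, on a subspace of codimension at most $2Ck$. With $C_0=C_1$ this gives $N_\Omega(V)\leq2Ck$.
\end{proof}


\appendix

\section{Potential theory}\label{sec:potential}

We use the following standard facts; see \cite{ArGa} and \cite[Chapters 1 and 2]{FuOsTa}.
\begin{itemize}
\item For every finite measure $\nu$ on $\Omega$, the potential $G\nu$ is locally integrable and $-\Delta G\nu=\nu$.
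\item A subharmonic function that is bounded above by a potential is non-positive. A non-negative superharmonic function that is bounded above by a potential is a potential.
\item The space $H$ embeds continuously into $L^2_\loc(\Omega)$. A potential $G\nu$ belongs to $H$ if and only if $\iint G\,d\nu\,d\nu<\infty$, and then $\langle u,G\nu\rangle_H=\int u\,d\nu$ for continuous $u\in H$.
\end{itemize}

\begin{lemma}\label{truncation}
The functions $g_{x,t}=\min\{G_x,t\}$, $t\geq0$, belong to $H$ and satisfy
$$
\|g_{x,t}-g_{x,s}\|_H^2\leq|t-s|\,,\qquad\langle g_{x,s},g_{y,t}\rangle_H\leq g_{y,t}(x)\,.
$$
If $F\subset\{G_o>t\}$ has finite $\mu$-measure, then $\iint_{F\times F}G\,d\mu\,d\mu\geq t\mu(F)^2$.
\end{lemma}

\begin{proof}
If $\Omega$ is bounded and smooth, the flux of $-\nabla G_x$ through almost every level curve equals one. So the first inequality holds with equality, by the coarea formula. For general $\Omega$, we exhaust by bounded smooth sets. Their Green functions increase to $G$, and weak convergence in $H$ gives $g_{x,t}\in H$ and the first inequality.

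The function $g_{y,t}$ is continuous, superharmonic and bounded by $G_y$, so it is a potential $G\omega$. Hence
$$
\langle g_{x,s},g_{y,t}\rangle_H=\int g_{x,s}\,d\omega\leq\int G_x\,d\omega=g_{y,t}(x)\,.
$$
Finally, if $\nu=\1_F\mu$ has finite energy, then $t\mu(F)=\langle g_{o,t},G\nu\rangle_H\leq\sqrt t\,\|G\nu\|_H$, which is the last assertion.
\end{proof}

\begin{lemma}\label{maxprinciple}
Let $v\in L^1_\loc(\Omega)$ be bounded above by a potential. Suppose that $\Delta v\geq f$ in the sense of distributions, where $f\in L^1_\loc(\Omega)$ is non-negative on $\{v>0\}$. Then $v\leq0$ almost everywhere.
\end{lemma}

\begin{proof}
Kato's inequality \cite[Chapter 6]{Po} gives $\Delta v_+\geq\1_{\{v>0\}}f\geq0$. So $v_+$ agrees almost everywhere with a subharmonic function, and it is bounded above by a potential.
\end{proof}

For the rest of the paper, $\mu$ is finite and $K$ is Hilbert--Schmidt. The function
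$$
r_x:=G_x-\alpha\,G(R_\alpha(x,\cdot)\mu)
$$
agrees $\mu$-a.e.\ with $R_\alpha(x,\cdot)$ and solves $(-\Delta+\alpha V)r_x=\delta_x$ in $\Omega$. Similarly, for $h\in L^2(\mu)$ we identify $R_\alpha h$ with $G((h-\alpha R_\alpha h)\mu)$, which solves $(-\Delta+\alpha V)R_\alpha h=Vh$. All these functions are differences of potentials.

\begin{lemma}\label{resolvent}
We have $r_x\geq0$ and $\alpha R_\alpha1\leq1$. For $t\geq0$, the function $u=(G_x-t)_+$ satisfies $u\leq r_x+\alpha R_\alpha u$. If $r_x^F$ denotes the function $r_x$ for the potential $V\1_F$, then $r_x\leq r_x^F$.
\end{lemma}

\begin{proof}
Each of the functions
$$
v=-r_x\,,\qquad v=\alpha R_\alpha1-1\,,\qquad v=u-r_x-\alpha R_\alpha u
$$
is bounded above by a potential and satisfies $\Delta v\geq\alpha Vv$. For the third one we use $-\Delta u\leq\delta_x$, which holds because $u=G_x-g_{x,t}$ and $g_{x,t}$ is superharmonic. Since $r_x\geq0$ by the first case, $v=r_x-r_x^F$ satisfies $\Delta v\geq\alpha V\1_Fv$. In all four cases Lemma \ref{maxprinciple} gives $v\leq0$.
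\end{proof}


\section{The local Weyl bound}\label{sec:local}

\begin{proof}[Proof of Lemma \ref{local}]
Let $x$ be a Lebesgue point with $v_0:=V(x)>0$, and fix a disc $D=\{|\xi|<\ell\}$. For large $\alpha$, the functions
$$
V_\alpha(\xi):=V(x+\alpha^{-1/2}\xi)\,,\qquad q_\alpha(\xi):=r_x(x+\alpha^{-1/2}\xi)\geq0
$$
are defined on $D$ and satisfy $(-\Delta+V_\alpha)q_\alpha=\delta_0$ and $\rho_\alpha(x)\geq\int_Dq_\alpha^2V_\alpha\,d\xi$.

Let $k_\ell$ be the Dirichlet Green function of $-\Delta+v_0$ on $D$ with pole at $0$, and put $e_\alpha:=|V_\alpha-v_0|\,k_\ell$. Since $0\leq k_\ell(\xi)\leq(2\pi)^{-1}\ln(\ell/|\xi|)$ and $x$ is a Lebesgue point,
$$
\int_De_\alpha\,d\xi\leq\frac1{2\pi}\int_0^\ell\int_{|\xi|<s}|V_\alpha-v_0|\,d\xi\,\frac{ds}s\to0\,.
$$
Hence the Green potential $p_\alpha$ of $e_\alpha$ in $D$ tends to zero in $L^1(D)$. The function $v=k_\ell-p_\alpha-q_\alpha$ is bounded above by the Green function of $D$ with pole at $0$, and
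$$
\Delta v=v_0k_\ell+e_\alpha-V_\alpha q_\alpha\geq V_\alpha(k_\ell-q_\alpha)\,.
$$
The right side is non-negative where $v>0$. Lemma \ref{maxprinciple}, applied in $D$, gives $q_\alpha\geq(k_\ell-p_\alpha)_+$. As $p_\alpha\to0$ and $V_\alpha\to v_0$ in measure, Fatou's lemma yields
$$
\liminf_{\alpha\to\infty}\rho_\alpha(x)\geq v_0\int_Dk_\ell^2\,d\xi\,.
$$
As $\ell\to\infty$, $k_\ell$ increases to the decaying fundamental solution of $-\Delta+v_0$. By Plancherel's theorem, the right side tends to
$$
\frac{v_0}{(2\pi)^2}\int_{\R^2}\frac{d\eta}{(|\eta|^2+v_0)^2}=\frac1{4\pi}\,.\qedhere
$$
\end{proof}


\begin{thebibliography}{99}

\bibitem{ArGa} D. H. Armitage and S. J. Gardiner, \emph{Classical potential theory}, Springer, London, 2001.

\bibitem{BiLa} M. Sh. Birman and A. Laptev, \emph{The negative discrete spectrum of a two-dimensional Schr\"odinger operator}, Comm. Pure Appl. Math. \textbf{49} (1996), 967--997.

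\bibitem{ChOr} R. V. Chacon and D. S. Ornstein, \emph{A general ergodic theorem}, Illinois J. Math. \textbf{4} (1960), 153--160.

\bibitem{Cw} M. Cwikel, \emph{Weak type estimates for singular values and the number of bound states of Schr\"odinger operators}, Ann. of Math. \textbf{106} (1977), 93--100.

\bibitem{Fe} C. Fefferman, \emph{The uncertainty principle}, Bull. Amer. Math. Soc. \textbf{9} (1983), 129--206.

\bibitem{FrLa} R. L. Frank and A. Laptev, \emph{Bound on the number of negative eigenvalues of two-dimensional Schr\"odinger operators on domains}, arXiv:1712.03167.

\bibitem{FuOsTa} M. Fukushima, Y. Oshima and M. Takeda, \emph{Dirichlet forms and symmetric Markov processes}, 2nd ed., de Gruyter, Berlin, 2011.

\bibitem{GrNa} A. Grigor'yan and N. Nadirashvili, \emph{Negative eigenvalues of two-dimensional Schr\"odinger operators}, arXiv:1112.4986.

\bibitem{GrNeYa} A. Grigor'yan, Yu. Netrusov and S.-T. Yau, \emph{Eigenvalues of elliptic operators and geometric applications}, Surveys in Differential Geometry IX (2004), 147--218.

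\bibitem{GrTe} A. Grigor'yan and A. Telcs, \emph{Two-sided estimates of heat kernels on metric measure spaces}, arXiv:1205.5627.

\bibitem{KaSh} M. Karuhanga and E. Shargorodsky, \emph{On negative eigenvalues of two-dimensional Schr\"odinger operators with singular potentials}, arXiv:1912.05447.

\bibitem{KeSa} R. Kerman and E. Sawyer, \emph{The trace inequality and eigenvalue estimates for Schr\"odinger operators}, Ann. Inst. Fourier \textbf{36} (1986), 207--228.

\bibitem{LaSo1} A. Laptev and M. Solomyak, \emph{On the negative spectrum of the two-dimensional Schr\"odinger operator with radial potential}, Comm. Math. Phys. \textbf{314} (2012), 229--241.

\bibitem{LaSo2} A. Laptev and M. Solomyak, \emph{On spectral estimates for two-dimensional Schr\"odinger operators}, J. Spectr. Theory \textbf{3} (2013), 505--515.

\bibitem{LeOvTr} J. R. Lee, S. Oveis Gharan and L. Trevisan, \emph{Multiway spectral partitioning and higher-order Cheeger inequalities}, J. ACM \textbf{61} (2014), Art. 37.

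\bibitem{Ma} V. Maz'ya, \emph{Sobolev spaces with applications to elliptic partial differential equations}, 2nd ed., Springer, Heidelberg, 2011.

\bibitem{NuRo} M. Nursultanov and G. Rozenblum, \emph{Negative eigenvalue estimates for polyharmonic Schr\"odinger operators with measure-potentials: the subcritical case}, arXiv:2607.20098.

\bibitem{Po} A. C. Ponce, \emph{Elliptic PDEs, measures and capacities}, European Mathematical Society, Z\"urich, 2016.

\bibitem{Ro} G. V. Rozenblum, \emph{Distribution of the discrete spectrum of singular differential operators}, Dokl. Akad. Nauk SSSR \textbf{202} (1972), 1012--1015.

\bibitem{Sh} E. Shargorodsky, \emph{On negative eigenvalues of two-dimensional Schr\"odinger operators}, arXiv:1203.4833.

\bibitem{So} M. Solomyak, \emph{Piecewise-polynomial approximation of functions from $H^\ell((0,1)^d)$, $2\ell=d$, and applications to the spectral theory of the Schr\"odinger operator}, Israel J. Math. \textbf{86} (1994), 253--275.

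\end{thebibliography}

\end{document}
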